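\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\QS}{QS}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Db}{\mathbf D^{\mathrm b}}
\newcommand{\ii}{\mathrm i}
\newcommand{\tX}{\widetilde X}
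\newcommand{\tT}{\widetilde T}
\newcommand{\tM}{\widetilde M}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tPhi}{\widetilde\Phi}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\te}{\tilde\eta}
\newcommand{\ttau}{\tilde\tau}

\begin{document}

\title{On the derived categories of Fano manifolds\\ with a GKM torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Lefschetz exceptional collections of the shape predicted by Kuznetsov and Smirnov on every Fano manifold with a torus action whose tangent weights at each fixed point are primitive and pairwise non-proportional. The residual category splits into completely orthogonal pieces indexed by points of the quantum spectrum. Besides all homogeneous spaces $\mathrm G/\mathrm P$, this covers Fano Schubert varieties, toric Fano manifolds and wonderful compactifications of adjoint groups.
\end{abstract}

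\maketitle

\section{Introduction}

Every rational homogeneous space $\mathrm G/\mathrm P$ has a full exceptional collection, by Samokhin and van der Kallen \cite{SvdK}. Its big quantum cohomology is generically semisimple, by Li, Liu, Yu and Zhang \cite{LLYZ}. Kuznetsov and Smirnov \cite[Conjecture 1.3]{KS21} predict much more: on a Fano manifold with this semisimplicity property, the \emph{small} quantum cohomology should prescribe the shape of a Lefschetz collection.

Smirnov \cite{Sm} confirmed this for the adjoint Grassmannian of type $\mathrm F_4$ by constructing a full rectangular Lefschetz collection. Other cases are treated in \cite{KS20,KS21,BKS}, a non-homogeneous example in \cite{GPPS}, and partial results in type $\mathrm E$ in \cite{BFS,Bo}; see also the survey \cite{Fo}. These works rely on explicit bundles and treat one variety or one series at a time.

In this paper we replace homogeneity by a local condition on a torus action. We call an action of a torus $T$ on a complex projective manifold $X$ a \textsf{primitive GKM action} if at every fixed point the tangent weights are primitive characters and are pairwise non-proportional. Such actions exist on
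\begin{itemize}
\item all $\mathrm G/\mathrm P$, since roots are primitive in the root lattice;
\item all smooth subvarieties of $\mathrm G/\mathrm P$ stable under a maximal torus, such as smooth Schubert varieties (odd symplectic Grassmannians among them) and regular semisimple Hessenberg varieties;
\item toric manifolds and wonderful compactifications of adjoint groups;
\item products of these.
\end{itemize}

Let $X$ be a Fano manifold of index $m$, so that $\omega_X=\cO_X(-m)$. Let $\QS_X$ be the spectrum of its small quantum cohomology with all quantum parameters equal to $1$. It is a finite scheme with an action of $\mu_m$ and a function $\kappa=c_1(X)$. Write $\QS_X=\QS_X^\times\sqcup\QS_X^\circ$, where $\kappa$ is invertible on the first part and nilpotent on the second.

\begin{theorem}\label{thm:main}
Let $X$ be a complex Fano manifold with a primitive GKM action, and put $k=\operatorname{length}(\QS_X^\times)/m$. There is an exceptional collection $E_1,\dots,E_k$ such that for $\cA=\langle E_1,\dots,E_k\rangle$ we have a semiorthogonal decomposition
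\begin{equation}\label{eq:main}
\Db(X)=\langle\cR,\cA,\cA(1),\dots,\cA(m-1)\rangle
\end{equation}
with the following properties.
\begin{enumerate}
\item There is a completely orthogonal decomposition $\cR=\bigoplus_{\zeta\in\QS_X^\circ}\cR_\zeta$. Each $\cR_\zeta$ is generated by an exceptional collection whose length is the length of $\QS_X$ at $\zeta$.
\item The induced polarization $F\mapsto\mathbf L_{\cA}(F(1))$ takes $\cR_\zeta$ to $\cR_{g\zeta}$, where $g$ is a generator of $\mu_m$.
\item The group $\Aut(X)$ preserves $\cA$ and permutes the categories $\cR_\zeta$.
\end{enumerate}
If $\Aut(X)$ is connected, or $\QS_X^\times$ is reduced, or $X=\mathrm G/\mathrm P$, then the $E_i$ can be chosen so that $\Aut(X)$ permutes them.
\end{theorem}

\begin{corollary}
The conjecture \cite[Conjecture 1.3]{KS21} holds for all $\mathrm G/\mathrm P$, and for all Fano manifolds with a primitive GKM action and connected automorphism group. A Fano manifold with a primitive GKM action on which $\kappa$ is invertible has a full rectangular Lefschetz collection.
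\end{corollary}

For the adjoint Grassmannian of type $\mathrm F_4$ the function $\kappa$ is invertible \cite{PS}. So the existence of the decomposition of \cite{Sm} is the case $k=3$, $m=8$, $\cR=0$.

\begin{remark}
The objects of \cite{Sm} are explicit vector bundles. Ours are obtained by mutations, and we do not prove that they can be chosen to be vector bundles. Outside the three cases listed in Theorem \ref{thm:main} we prove $\Aut(X)$-invariance of the subcategories only. Primitivity of the weights is not part of the usual GKM condition; we use it in Lemma \ref{lem:circle}.
\end{remark}

The proof has three steps. First, we deform the quantum spectrum over a plane $\bC^2$ using Seidel elements. Near infinity the eigenvalues lie on concentric circles. These correspond to the walls in a variation of GIT quotients of $X\times\bC^2$, and the walls provide exceptional collections. Second, we prove that the collections arising in different directions are related by the mutations that the eigenvalues prescribe. This depends only on the tangent weights at one fixed point, so it can be checked on $(\bP^1)^n$. Third, a theorem of Hartogs type extends the structure from infinity to the origin.

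Mutating exceptional collections along the motion of eigenvalues is Dubrovin's idea; see \cite{CDG,SS}, and \cite{HKLS} for a recent global use of it. The match between circles of critical values and GIT walls in the toric case is due to \cite{DKK,BDFKK}. The relation between Seidel elements and GIT quotients comes from the work of Teleman and Iritani, see \cite{Ir2}.

In \S\ref{sec:prelim} we introduce markings, prove the extension lemma and recall Seidel elements. The first two steps are carried out in \S\ref{sec:construction} and \S\ref{sec:compat}. Theorem \ref{thm:main} is deduced in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$ and consider exceptional objects up to shift.

\subsection{Markings}

Let $\cD$ be the derived category of a smooth proper Deligne--Mumford stack. A \textsf{configuration} is a finite set $A$ with a map $u\colon A\to\bC$.

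Suppose first that $u$ is injective. A \textsf{system of paths} consists of disjoint embedded paths from the points $u(a)$ to $+\infty$, numbered clockwise at infinity. The braid group acts simply transitively on isotopy classes of systems, and it acts by mutations on full exceptional collections of length $|A|$. A \textsf{marking} by $\cD$ is an equivariant map from systems to collections. Thus one full exceptional collection, attached to one system, defines a marking. Markings can be transported along any motion of the points. We use the following standard consequences of the braid relations \cite{BK}.

\begin{itemize}
\item The object attached to a path depends only on its isotopy class. Pulling the path across a point mutates the object.
\item We allow paths that go to infinity in a direction $\phi\in\bR$, and continue them to $+\infty$ by turning through the angle $-\phi$ far away. Replacing $\phi$ by $\phi-2\pi$ applies the inverse Serre functor. If $\phi$ is an argument of $u(a)$, the outward ray from $u(a)$ gives the \textsf{radial object} of $(a,\phi)$.
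\item Suppose the points lie in disjoint discs. A system of paths from the discs gives a semiorthogonal decomposition, and each component marks the points in its disc. Moving points inside the discs preserves the decomposition. Moving the discs changes it by mutation functors, which carry the inner markings along.
\end{itemize}
Groups of points in a disc are \textsf{orthogonal} if their objects in the inner marking are completely orthogonal. If the points of a disc are partitioned into orthogonal groups, this remains so for every system and every motion inside the disc. The groups then \emph{move independently}, because all mutations between them are trivial.

If $u$ is not injective, a marking means a marking of a small injective perturbation in which points with the same value of $u$ are pairwise orthogonal.

A \textsf{family} over a connected complex manifold $U$ is a finite, flat, generically unramified map $Z\to U$ with a holomorphic function $u$ on $Z$. Unramified points are called \textsf{simple}. Let $D\subset U$ be a hypersurface outside which all points are simple and the number of values of $u$ is constant. The markings of the fibers form a local system of sets on $U\setminus D$. A section is \textsf{split at $s\in U$} if, in nearby fibers, the groups of points tending to distinct points of $Z_s$ with the same value of $u$ are orthogonal. A \textsf{marking of the family} is a section that is split everywhere. It is determined by one fiber.

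Our categories will be equivariant derived categories $\Db_H(Y)$, where $H$ is a subgroup of a torus acting on $Y$. Let $M_0$ be the group of characters of this torus that are trivial on $H$. Our families will come with an $M_0$-covering $\tZ\to Z$. It is then part of a marking that each point of $\tZ$ determines a torus-equivariant lift of its objects, and that $M_0$ acts on these lifts by twists. Mutations lift canonically, so everything below holds with this extra structure.

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item Suppose a loop of configurations stays in fixed disjoint discs and preserves a marking. Suppose the points in one disc lie in smaller disjoint discs that make one rigid full turn. Then these groups of points are orthogonal.
\item Suppose $du=\sum y_j\,ds_j$, where $s_j$ are coordinates on $U$ and $y_j$ are functions on $Z$. For any section, the groups tending to points of $Z_s$ with the same $u$ and different $y=(y_j)$ are orthogonal.
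\end{enumerate}
\end{lemma}

\begin{proof}
The full turn acts on the components of the small discs by the Serre functor of the component of the big disc, or by its inverse. A semiorthogonal decomposition preserved by the Serre functor is completely orthogonal. This proves (1). For (2), restrict to a generic line $s+\varepsilon v$. On a sheet tending to $a\in Z_s$ we have $u=u(a)+\varepsilon\sum y_j(a)v_j+o(\varepsilon)$, so (1) applies to a small circle.
\end{proof}

A point of $Z$ is a \textsf{cusp} if near it $Z$ is the double cover branched along a smooth hypersurface $\psi=0$, and the two values of $u$ satisfy $(u_+-u_-)^2=\psi^3$.

\begin{lemma}\label{lem:stable}
Suppose a marking is given near $s$, and every point of $Z_s$ is simple or a cusp. On a neighbourhood of $s$ it induces a marking of every sufficiently small perturbation of the family in which the cusps remain cusps.
\end{lemma}

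\begin{proof}
The points stay in fixed discs, and the groups belonging to distinct points of $Z_s$ move independently. The monodromy of a cusp is generated by the cube of a half twist, both before and after the perturbation.
\end{proof}

\subsection{Extension of markings}

\begin{lemma}\label{lem:hartogs}
Let $Z$ be a family over a pseudoconvex domain $U\subset\bC^l$. Let $\Omega\subset U$ be a subdomain such that every holomorphic function on $\Omega$ extends to $U$. Then every marking over $\Omega$ extends to a marking over $U$.
\end{lemma}

\begin{proof}
We first extend the section. By the theorem of Grauert and Remmert \cite[\S3.4]{JP}, every holomorphic function on $\Omega\setminus D$ extends to $U\setminus D$. Our section is a holomorphic map from $\Omega\setminus D$ to a connected covering of $U\setminus D$. A covering of a Stein manifold is Stein \cite{St}, so it is a closed submanifold of an affine space. Hence the map extends to $U\setminus D$. It is still a section by the identity theorem.

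Let $U_0$ be the open set where this section is split. Every irreducible component of $D$ meets $\Omega$, because its complement in $U$ is a domain of holomorphy. Outside a proper analytic subset of the component, the family is topologically locally trivial along it, so being split is a locally constant condition there. Hence $U\setminus U_0$ lies in an analytic set of codimension at least two.

Fix $s\in U$. Over a small neighbourhood, let $Z'$ be the connected component of $Z$ through a given point of $Z_s$. Add a parameter $c$, and replace $u$ by $u+c$ on $Z'$. Orthogonal groups move independently, so the section extends to a neighbourhood of $U_0\times\{0\}$. By the codimension bound, this neighbourhood contains a Hartogs figure whose hull contains $(s,0)$. By the first paragraph the section extends to this hull. Now apply Lemma \ref{lem:twist}(1) to a small circle in $c$, over a point very close to $s$. It shows that $Z'$ is orthogonal to the other points with the same value.
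\end{proof}

\subsection{Seidel elements}

From now on $X$ is as in Theorem \ref{thm:main}. We may assume that $n=\dim X\ge2$ and that $T$ is a maximal torus of $\Aut(X)$. Let $M$ be its character lattice, $\mathfrak t$ its Lie algebra, and $\Phi_p\subset M$ the set of tangent weights at a fixed point $p$. We write $x^\alpha$ for $\alpha\otimes x\in M\otimes\bC^*$.

For $\tau\in H^2_T(X,\bC)$ let $\tau_p\in M_\bC$ be its restriction to $p$. We keep $\Re\tau$ in a bounded convex open set. Let $\Sigma_\tau$ be the spectrum of the equivariant small quantum cohomology with Novikov variables $Q^d=e^{\tau\cdot d}$. It has a finite flat map $\lambda\colon\Sigma_\tau\to\mathfrak t$ of degree $|X^T|$, and a function $\kappa=c_1^T(X)$.

\begin{lemma}\label{lem:seidel}
There is a morphism $S\colon\Sigma_\tau\to M\otimes\bC^*$ that is holomorphic in $\tau$, is periodic under $2\pi\ii H^2_T(X,\bZ)$ and commutes with complex conjugation. For fixed $\tau$ it satisfies
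\begin{equation}\label{eq:lagr}
d\kappa=\langle d\log S,\lambda\rangle .
\end{equation}
Fix $\varepsilon>0$. Where $|\lambda|$ is large and $|\alpha(\lambda)|\ge\varepsilon|\lambda|$ for all $\alpha\in\Phi_p$, there is an unramified sheet of $\Sigma_\tau$ on which
\begin{equation}\label{eq:asymp}
\kappa=\sum_{\alpha\in\Phi_p}\alpha(\lambda)+O(1),\qquad
S=e^{-\tau_p}\prod_{\alpha\in\Phi_p}\alpha(\lambda)^\alpha\cdot\big(1+O(|\lambda|^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Each cocharacter $\xi$ has a shift operator. Its value at $\hbar=0$ is quantum multiplication by the Seidel element of $\xi$. By \cite[\S3]{Ir1}, the fundamental solution of the quantum connection conjugates the shift operator into an operator $\operatorname{diag}(\Delta_p)e^{-\hbar\partial_\xi}$ in the fixed point basis. After multiplication by a monomial in $e^\tau$ we have $\Delta_p|_{\hbar=0}=e^{-\tau_p(\xi)}\prod\alpha(\lambda)^{\alpha(\xi)}$, and the Seidel elements are multiplicative in $\xi$. They have rational coefficients, and they are finite sums because $X$ is Fano. This defines $S$.

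By \cite{Gi} the fundamental solution has the form $\operatorname{diag}(e^{u_p/\hbar})\,\mathsf R$. Here $\mathsf R$ is an invertible power series in $\hbar$ and $Q$ whose value at $\hbar=0$ diagonalizes the quantum product. Moreover $u_p=\sum_{d\ne0}u_{p,d}(\lambda)Q^d$, with $u_{p,d}$ homogeneous of degree $1-c_1\cdot d$. Hence on the $p$-th formal branch
\[
\kappa=\sum\alpha(\lambda)+\sum_d(c_1\cdot d)\,u_{p,d}Q^d,\qquad
\log S=-\tau_p+\sum\alpha\log\alpha(\lambda)-d_\lambda u_p .
\]
Euler's identity gives \eqref{eq:lagr}. If no $\alpha\in\Phi_p$ vanishes at $\lambda$, the branch is unramified at $Q=0$, so it is holomorphic for small $Q$. By homogeneity large $\lambda$ is equivalent to small $Q$, and \eqref{eq:asymp} follows.
\end{proof}

\section{Construction of the exceptional collections}\label{sec:construction}

\subsection{A deformation of the quantum spectrum}\label{ss:deform}

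Choose a cocharacter $\xi_2^0$ on which no tangent weight vanishes, and a generic cocharacter $\xi_1^0$. Put $\xi_j=\xi_j^0/N_j$ with $N_1\gg N_2\gg1$.

Let $\tX=X\times\bC^2$ and $\tT=T\times(\bC^*)^2$. The character lattice of $\tT$ is $\tM=M\oplus\bZ\beta_1\oplus\bZ\beta_2$, and the tangent weights at $p=(p,0)$ are $\tPhi_p=\Phi_p\cup\{\beta_1,\beta_2\}$. Let $H\subset\tT$ be the two-dimensional torus with Lie algebra
\[
\fh=\{\tl=(\lambda,w_1,w_2)\mid\lambda=-w_1\xi_1-w_2\xi_2\}.
\]
The group $\Gamma=H\cap T$ is finite, and $\Db_H(X\times(\bC^*)^2)=\Db_\Gamma(X)$. For $\eta\in M_\bC$ put $\te=\eta+\sum\eta(\xi_j)\beta_j$; this identifies $M_\bC$ with $\fh^\perp$. Let $M_0\subset M$ be the character group of $T/\Gamma=\tT/H$.

For $s\in\bC^2$ define
\[
\tZ_{\tau,s}=\{(\sigma,\eta)\in\Sigma_\tau\times M_\bC\mid e^\eta=S(\sigma),\ (\lambda(\sigma),w_1,w_2)\in\fh\},\qquad w_j=s_je^{\eta(\xi_j)}.
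\]
Put $u=\kappa+w_1+w_2$ and $Z=\tZ/2\pi\ii M_0$. By \eqref{eq:lagr}, for fixed $\tau$ we have
\begin{equation}\label{eq:du}
du=w_1\,d\log s_1+w_2\,d\log s_2 .
\end{equation}

Since $S$ is algebraic, $|\Re\eta|=O(\log(2+|\lambda|))$. For small $\xi_j$ the equations therefore give $|\lambda|\le C|s|(2+|\lambda|)^{1/2}$. So $Z$ is finite over the space of $(\tau,s)$. It is flat, being a complete intersection in a Cohen--Macaulay space. At $s=0$ it is a $|\Gamma|$-fold covering of the non-equivariant quantum spectrum, so its degree is $|\Gamma|\,|X^T|$. We shall see that it is generically unramified.

For $s_1s_2\ne0$ we use the parameter $\ttau=\tau+\sum\beta_j\log s_j\in H^2_{\tT}(\tX,\bC)$. A marking is \textsf{symmetric} if
\begin{itemize}
\item for every $\tT$-equivariant line bundle $L$ on $\tX$, replacing $\ttau$ by $\ttau+2\pi\ii c_1(L)$, which does not change the fiber of $\tZ$, twists all objects by $L$;
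\item complex conjugation of $\ttau$, of the points and of the paths replaces all objects by their duals.
\end{itemize}
Our goal until the end of \S\ref{sec:compat} is the following result.

\begin{theorem}\label{thm:marking}
The family $Z$ has a symmetric marking by $\Db_\Gamma(X)$.
\end{theorem}

\subsection{Walls}\label{ss:walls}

Identify $\fh_\bR^*$ with $\bR^2$ by the basis $\beta_1,\beta_2$. The points $b_p=\sum_{\gamma\in\tPhi_p}\gamma$ are close to $(1,1)$. They are the vertices of a plane graph with one edge for each one-dimensional $\tT$-orbit $e\subset\tX$. If $e$ has weight $\gamma_0$ at $p\in\bar e$, its edge leaves $b_p$ in the direction $-\gamma_0$. It is a half-line if $\gamma_0=\beta_j$, and otherwise it ends at $b_{p'}=b_p-(c_1\cdot\bar e)\gamma_0$. The vertices and the crossing points of non-parallel edges are called \textsf{special}.

Our choice of $\xi_1,\xi_2$ gives the following properties.
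\begin{enumerate}
\item[(a)] The weights in $\tPhi_p$ are pairwise non-proportional on $\fh$.
\item[(b)] If $0\ne h\in\fh$ is killed by a weight in $\tPhi_p$, then one of $|\beta_1(h)|,|\beta_2(h)|$ is more than twice the sum of all the other $|\gamma(h)|$.
\item[(c)] The binary form $\det\big(\sum\gamma\otimes\gamma/\gamma(\tl)\big)\prod\gamma(\tl)$, where $\gamma$ runs over $\tPhi_p$, has simple zeros.
\item[(d)] No ray from the origin contains two special points.
\end{enumerate}
Indeed, (a) holds because $\xi_1^0$ is generic, and (b) because $N_1\gg N_2\gg1$. For (c) and (d) use the basis $\xi_1^0,\xi_2^0$ of $\fh$. In it the weights $\alpha$ are fixed and $\beta_j$ is proportional to $N_j$. After normalization the form in (c) tends to $\prod_{\alpha\in\Phi_p}\alpha$, which has simple zeros. Changing $N_1,N_2$ translates the graph, so (d) only excludes finitely many lines in the $(N_1,N_2)$-plane.

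For $v\in\bR^2$ let $Y_v\subset\tX$ be the $H$-semistable locus for $\omega_{\tX}^{-1}$ twisted by $-v$. The walls are the edges of the graph. Off the walls, $[Y_v/H]$ is a smooth proper Deligne--Mumford stack. We have $Y_0=X\times(\bC^*)^2$. Along a ray with a positive coordinate, $Y_v$ is eventually empty.

For an edge $e$ let $h_e$ be the primitive cocharacter of $H$ with $\gamma_0(h_e)=0$ and $d_e:=b_p(h_e)>0$. Let $n_e$ be the sum of $|\gamma(h_e)|$ over the $\gamma\in\tPhi_p$ with $\gamma(h_e)<0$. By (b),
\begin{equation}\label{eq:small}
n_e<d_e .
\end{equation}
Let $V_e$ be the attracting set of the orbit $e$ under $h_e$. Crossing the edge away from the origin changes a semistable locus $Y$ into $Y'$, by removing $V_e$ and adding the repelling set minus $e$. Put
\[
c_e(\phi)=\big(\Im\ttau_p(h_e)-d_e\phi\big)/2\pi .
\]

We recall the wall crossing theorem of \cite{BFK,HL}; see also \cite{HLS}. Suppose $c_e(\phi)\notin n_e/2+\bZ$. Every object of $\Db_H(Y')$ has a unique extension to $Y\cup e\cup Y'$ whose $h_e$-weights along $e$ lie in the interval of length $n_e$ centred at $c_e(\phi)$. Restricting it to $Y$ gives a fully faithful functor $\Psi_{e,\phi}$, and
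\begin{equation}\label{eq:wall}
\Db_H(Y)=\big\langle\Psi_{e,\phi}\Db_H(Y'),\ \cO_{V_e}\otimes\chi\ \big|\ c_e(\phi)<\chi(h_e)+n_e/2<c_e(\phi)+d_e\big\rangle .
\end{equation}
Here $\chi$ runs over the characters of the stabilizer of $e$ in $H$. The objects $\cO_{V_e}\otimes\chi$ are exceptional and ordered by $\chi(h_e)$. They are orthogonal when the values $\chi(h_e)$ agree. When $c_e(\phi)$ passes a value $\chi(h_e)+n_e/2$, the functor $\Psi_{e,\phi}$ is composed with the mutation through the corresponding objects.

Suppose several edges or vertices contain $v$. The corresponding closed orbits in $Y_v$ lie over different points of $Y_v/\!/H$. So the objects they contribute have disjoint supports, and their functors $\Psi$ commute.

\subsection{The spectrum near infinity}

Put $\ell(s)=(\log|s_1|,\log|s_2|)\in\bR^2$. Let $e$ be an edge, $p\in\bar e$, and $\tPhi_p=\{\gamma_0,\gamma_1,\dots,\gamma_{n+1}\}$.

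\begin{lemma}\label{lem:circle}
Suppose $\ell(s)$ lies in the cone over $e$, far from its boundary. Then $\tZ_{\tau,s}$ contains a set of simple points, the \textsf{circle of $e$}, with the following property. Let $a$ be one of them and let $\phi$ be an argument of $u(a)$. For $i\ge1$ one can choose $\log\gamma_i(\tl)$ with imaginary part close to $\phi$ if $\gamma_i(h_e)>0$, and close to $\phi-\pi$ otherwise. Then
\begin{equation}\label{eq:label}
\te+\ttau_p-\sum_{i\ge1}\gamma_i\log\gamma_i(\tl)=2\pi\ii\chi+o(1)\pmod{\bC\gamma_0}
\end{equation}
for a unique \textsf{label} $\chi\in\tM/\bZ\gamma_0$. The map $(a,\phi)\mapsto\chi$ is bijective and does not depend on the choice of $p\in\bar e$. Moreover
\begin{equation}\label{eq:position}
d_e\log|u|=\Re\ttau_p(h_e)+\mathrm{const}_e+o(1),\qquad c_e(\phi)=\chi(h_e)+n_e/2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $\widetilde S=S\prod(w_j/s_j)^{\beta_j}$. The equations of $\tZ$ say that $\tl\in\fh$ and $e^{\te}=\widetilde S$. Let $t$ be a linear function on $\fh$ with $t(h_e)=1$. Consider the region where $|t|$ is large and $|\gamma_0(\tl)|\le\varepsilon|t|$. We claim that on the part of $\Sigma_\tau$ belonging to $e$ there is a function $x$ such that
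\begin{equation}\label{eq:edge}
\widetilde S=e^{-\ttau_p}x^{\gamma_0}\prod_{i\ge1}\big(t\gamma_i(h_e)\big)^{\gamma_i}\cdot(1+O(\varepsilon)),\qquad u=d_et\,(1+O(\varepsilon)).
\end{equation}
If $\gamma_0=\beta_j$, this is \eqref{eq:asymp} with $x=w_j$.

Otherwise $\bar e\cong\bP^1$ joins $p$ to $p'$ and is a component of the fixed locus of $h_e$. By localization, the sheets of $p$ and $p'$ extend over the region to a double cover, which is open and closed in $\Sigma_\tau$ there. The weights at $p'$ are $-\gamma_0$ and $\gamma_i-k_i\gamma_0$, with $\sum k_i=c_1\cdot\bar e-2$. Also $\ttau_{p'}\equiv\ttau_p$ modulo $\gamma_0$.

Fix $t$. By \eqref{eq:asymp}, the second equality in \eqref{eq:edge} holds on both boundary circles $|\gamma_0(\tl)|=\varepsilon|t|$. So does the first, after pairing with any cocharacter killed by $\gamma_0$. By the maximum principle they hold inside. Since $\gamma_0$ is primitive, there is a cocharacter on which it equals $1$. We define $x$ by requiring that the first equality be exact on this cocharacter. This proves the claim.

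On the first boundary circle $x=\gamma_0(\tl)(1+O(\varepsilon))$. On the second, $|x|$ is of order $\varepsilon^{-1}|t|^{1-c_1\cdot\bar e}$. By the argument principle, $x$ takes each value of intermediate modulus exactly once. So $(t,x)$ are coordinates in this range.

Now fix $\chi\in\tM$. The condition $\te\in\fh^\perp$ becomes the equation
\[
\gamma_0\log x+\sum_{i\ge1}\gamma_i\log\big(t\gamma_i(h_e)\big)=\ttau_p-2\pi\ii\chi+O(\varepsilon)\quad\text{in }\fh^*.
\]
Up to the error term this is a linear system in $(\log t,\log x)$. It is non-degenerate because $d_e\ne0$. Its real part reads $\ell(s)=b_p\log|t|+\gamma_0\log|x/t|+O(1)$. So the hypothesis on $\ell(s)$ puts its solution well inside the range of our coordinates. Hence the exact equation has a unique solution nearby, and it is simple. Adding $\gamma_0$ to $\chi$ only changes the branch of $\log x$.

The label does not depend on $p$, by the congruences above. Evaluating the equation on $h_e$ gives \eqref{eq:position}.
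\end{proof}

The circle has $|\Gamma|\,|\gamma_0\wedge b_p|$ points in $Z$. If $\gamma_0=\beta_j$, they remain simple up to $s_j=0$; to see this, use $w_j/s_j$ instead of $x$. By \eqref{eq:position}, the circles of edges met earlier by the ray through $\ell(s)$ are much larger than those of edges met later.

Next we consider directions close to a vertex. Define the \textsf{local family} $\tZ^p$ over the space of $\ttau$ by
\[
\tl\in\fh,\quad\te\in\fh^\perp,\qquad e^{\te}=e^{-\ttau_p}\prod_{\gamma\in\tPhi_p}\gamma(\tl)^\gamma,\qquad u=b_p(\tl).
\]
The fibers of $Z^p=\tZ^p/2\pi\ii M_0$ are the fibers of the map $\tl\mapsto\prod\gamma(\tl)^\gamma$ to the torus dual to $H$. This map is finite by (a) and (b). Adding a real multiple of $b_p$ to $\ttau_p$ only rescales $\tl$ and $u$. Far from the line $\bR b_p$, every point $\tl$ is close to a line $\ker\gamma$. So there $\tZ^p$ consists of the circles of the edges at $p$ on the given side, labelled by \eqref{eq:label}.

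On $Z^p$ we have $du=d\ttau_p(\tl)$. The Jacobian matrix $\sum\gamma\otimes\gamma/\gamma(\tl)$ sends $\tl$ to $b_p\ne0$. Hence it is invertible where $u=0$, and by (c) all its degenerations are folds. At a fold, $\tl=(w_1,w_2)$ is a local coordinate, so \eqref{eq:du} shows that the fold is a cusp. The same holds for any small perturbation that satisfies \eqref{eq:du}.

The rays through the special points, together with $-\bR_+\beta_1$ and $-\bR_+\beta_2$, cut the set of directions with a positive coordinate into cones. A \textsf{sector} is the set of $s$ for which $\ell(s)$ lies in one of these cones, far from its boundary. The two extreme sectors include the large points of the axes $s_j=0$. A \textsf{strip} is the set of $s$ for which $\ell(s)$ is very large and at a bounded distance from the ray through a special point. We choose the strips wide enough to overlap the adjacent sectors. Then sectors and strips cover the complement of a bidisc in $\bC^2$.

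\begin{lemma}\label{lem:all}
Over a sector, $Z$ is the union of the circles of the edges met by the ray. Over a strip, $Z$ is the union of the circles of the edges whose interior meets the special ray, and of small perturbations of the $Z^p$ with $b_p$ on that ray.
\end{lemma}

\begin{proof}
These points exist by Lemma \ref{lem:circle} and \eqref{eq:asymp}, so it suffices to count them. In the sector adjacent to $s_2=0$ there are
\[
|\Gamma|\sum_p\Big(1-\sum_{\alpha\in\Phi_p}\alpha(\xi_1)\Big)=|\Gamma|\,|X^T|
\]
of them, because the weights cancel in pairs. This is the degree of $Z$. The count does not change across a strip, since $Z^p$ has constant degree.
\end{proof}

\subsection{Standard markings}

\begin{lemma}\label{lem:onewall}
Consider a family consisting of the circle of $e$ and of an inner family contained in a smaller concentric disc. Markings of the inner family by $\Db_H(Y')$ correspond bijectively to those markings of the whole family by $\Db_H(Y)$ in which the radial object with label $\chi$ is $\cO_{V_e}\otimes\chi$. An inner path, continued in the direction $\phi$, receives the image of its object under $\Psi_{e,\phi}$. Symmetric markings correspond to symmetric ones.
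\end{lemma}

\begin{proof}
Take the ray in the direction $\phi$ from the inner disc, followed by the radial paths with arguments in $(\phi-2\pi,\phi)$. By \eqref{eq:position} the prescribed objects are the terms of \eqref{eq:wall}, in the right order. Points of the circle can approach each other only if their values $\chi(h_e)$ agree, and then they are orthogonal. When they cross the ray, $\Psi_{e,\phi}$ changes by the required mutation. This proves the bijection.

Adding $2\pi\ii c_1(L)$ to $\ttau$ adds the weight of $L$ at $p$ to $\chi$, and its value on $h_e$ to $c_e(\phi)$. Conjugation changes the sign of $c_e(\phi)$ and replaces $\chi$ by $-\chi+\sum_{\gamma(h_e)<0}\gamma$. The last sum is the determinant of the normal bundle of $V_e$. So the two operations act by twisting and by duality.
\end{proof}

The lemma applies equally to several edges crossed at the same point, since their radial objects are orthogonal. Start from the empty quotient and apply it to all the edges along a ray, moving towards the origin. We obtain a symmetric marking by $\Db_\Gamma(X)$ over each sector, which we call \textsf{standard}.

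The standard marking depends on $s$ and not on $\log s$, because the line bundles $\cO\otimes\beta_j$ are trivial on $Y_0$. In the extreme sectors it extends across $s_j=0$, because there all points are simple and those that can collide are orthogonal.

\section{Proof of compatibility}\label{sec:compat}

In this section we show that the standard markings of adjacent sectors extend to a common marking over the strip between them.

For a fixed point $p$ consider the \textsf{model} $X'=(\bP^1)^n$ with its torus $T'=(\bC^*)^n$. The weights $\Phi_p$ embed $T$ into $T'$, and identify $T_pX$ with the tangent space of $X'$ at the origin. We use the same $\xi_1,\xi_2$, and hence the same $H$ and $\Gamma$, for $X$ and for its finitely many models. We choose $\xi_1,\xi_2$ so that all conditions of \S\ref{sec:construction} hold for the models too. In \S\ref{ss:model} and \S\ref{ss:rigid} all notation refers to a model.

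\subsection{Products of projective lines}\label{ss:model}

For $\bP^1$ the spectrum $\Sigma_\tau$ is given by $\lambda=x-q/x$, where $q=e^{\tau_0-\tau_\infty}$. We have $\kappa=x+q/x$ and $S=e^{-\tau_0}x$. So for the model, $\tZ$ is the critical locus and $u$ is the critical value of the function
\[
F=\sum_{i=1}^n\big(e^{\tau_{0,i}+\eta_i}+e^{-\tau_{\infty,i}-\eta_i}\big)+s_1e^{\eta(\xi_1)}+s_2e^{\eta(\xi_2)},\qquad\eta\in\bC^n .
\]

\begin{lemma}\label{lem:model}
Theorem \ref{thm:marking} holds for the model.
\end{lemma}

\begin{proof}
Choose $N\ge2$ such that $N\xi_1$ and $N\xi_2$ are integral.

\emph{Step 1: one variable.} Consider the critical points of $f=e^{\tau_0+\eta}+e^{-\tau_\infty-\eta}+re^{\eta/N}$ modulo $2\pi\ii N$. At $r=0$ let the radial object of $(\eta,\phi)$ be the line bundle with weights
\[
\big(\Im(\eta+\tau_0)-\phi\big)/2\pi\ \text{ at }0,\qquad\big(\Im(\eta+\tau_\infty)+\phi\big)/2\pi\ \text{ at }\infty .
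\]
These objects form the collections $\cO(k)\otimes\chi,\ \cO(k+1)\otimes\chi$, so they define a symmetric marking by $\Db_{\mu_N}(\bP^1)$.

The $\bC^*$-equivariant objects in two opposite directions have the Gram matrix of the infinite zigzag quiver. So do the corresponding Lefschetz thimbles of $f$ on $\bC$. Thus we can identify the lattice of thimbles with $K_{\bC^*}(\bP^1)$ so that Picard--Lefschetz transformations become mutations. After transport in $(\tau,r)$, the class of the object of any path is, up to sign, the class of its thimble.

An indecomposable equivariant object on $\bP^1$ is a shift of a line bundle or of a twisted structure sheaf of a multiple fixed point. It is therefore determined by its class. Hence the transport is single-valued. It is split by Lemma \ref{lem:twist}(2), since $\partial u/\partial r=e^{\eta/N}$ separates points. The first three derivatives of $f$ have no common zero, so all points are simple or cusps.

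\emph{Step 2: sums.} Two marked configurations give a marking of their sum, as follows. Use parallel rays in a generic direction, and attach $E_a\boxtimes E_b$ to the point $u(a)+u(b)$. When $a$ passes $a'$, these objects undergo the required mutations. When $(a,b)$ passes $(a',b')$ with $a\ne a'$ and $b\ne b'$, the orders in the two factors are opposite, so the two objects are orthogonal. The same observation shows that a sum of marked families is split.

Add $r\sum c_ie^{\eta_i/N}$ to $F$, where $0<c_1\ll\dots\ll c_n$, and consider the critical points modulo $2\pi\ii N\bZ^n$. As in \S\ref{ss:deform} they form a family over the space of $(\tau,r,s)$. Over $s=0$ we have just marked it by $\Db_{\mu_N^n}(X')$. The cusps of different factors occur at different values of $|r|$. So $F$ has only Morse and $\mathrm A_2$ singularities there, and by Lemma \ref{lem:stable} the marking extends to a neighbourhood of $s=0$.

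\emph{Step 3: extension.} Let $|r|$ be large. The critical values of the $i$-th factor are close to the vertices of two regular polygons. Their radii have orders $|c_ir|^{N/(N-1)}$ and $|c_ir|^{N/(N+1)}$, and so do the second derivatives. By the choice of the $c_i$, the sums of these values are at mutual distance at least $c|r|^{2/3}$, for some $c>0$.

At the critical points $|\Re\eta_i|\le2\log|r|+O(1)$. So for small $\xi_j$ the functions $e^{\eta(\xi_j)}$ are $O(|r|^{1/2})$ near them. Hence, for $|s|<R$ and $|r|$ large enough, no two critical values meet, and the marking extends to this region. Together with a neighbourhood of $s=0$ it forms a Hartogs figure. Since $R$ is arbitrary, Lemma \ref{lem:hartogs} extends the marking to all $(\tau,r,s)$.

Finally restrict to $r=0$. At $s=0$ the marking is symmetric, and $M_0$ acts on it by twists. By uniqueness of continuation the same holds for all $s$. Distinct points that differ by $M_0$ have the same value, so they are orthogonal. Thus the marking descends to a symmetric marking of $Z$ by $\Db_\Gamma(X')$.
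\end{proof}

\subsection{Identification of the objects}\label{ss:rigid}

\begin{lemma}\label{lem:rigid}
A symmetric marking of the model is standard over every sector.
\end{lemma}

\begin{proof}
We may take $\Re\tau$ generic. Then \eqref{eq:position} shows that even the circles of overlapping edges have different radii, so we can cross the edges one at a time. By Lemma \ref{lem:onewall} and induction, it suffices to find the radial objects of the outermost circle in a symmetric marking by $\Db_H(Y)$. Let $e$ be its edge. Write $\deg L$ for the $h_e$-weight of a line bundle $L$ along $e$.

By \eqref{eq:position} the circle consists of $d_e$ tight groups of points. Let $E$ and $E'$ be objects of one group, whose paths leave the group radially. By symmetry, twisting by $L$ moves them to the group $\deg L$ steps further clockwise. Hence
\begin{equation}\label{eq:vanish}
\Ext^\bullet_H(E\otimes L,E')=0\qquad\text{for }0<\deg L<d_e .
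\end{equation}

The subvariety $\iota\colon P=V_e\cap Y\hookrightarrow Y$ is the transversal intersection of the toric divisors $D_j$ that correspond to the weights with $\gamma_j(h_e)<0$. By \eqref{eq:small} and \eqref{eq:vanish} the natural maps $E(-D_j)\to E$ vanish. So $E$ is a direct summand of $E\otimes\cO_{D_j}$ for each $j$, and therefore of $\iota_*\iota^*E$.

Decompose $\iota^*E$ by the characters of the subtorus of $\tT$ that acts trivially on $P$. This subtorus scales the normal directions independently. So on each isotypic part the $\tT$-equivariant functor $\iota_*$ is fully faithful. Since $E$ is indecomposable, $E=\iota_*G$ for an isotypic $G$. Likewise $E'=\iota_*G'$. By the same weight argument,
\begin{equation}\label{eq:koszul}
\Ext^\bullet_H(E\otimes L,E')=\bigoplus_k\Ext^{\bullet-k}_H(G\otimes L,G'\otimes\Lambda^kN_{P/Y}).
\end{equation}
The first and the last summands, together with \eqref{eq:small}, give $\Ext_H^\bullet(G\otimes L,G')=0$ for $0<\deg L<d_e+n_e$.

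The stack $[P/H]$ is a quotient of a weighted projective stack by a finite diagonal group, and its weights add up to $d_e+n_e$. The line bundles of degrees $0,\dots,d_e+n_e-1$ form a full exceptional collection on it. So $G^\vee\otimes G'$ is a direct sum of shifts of line bundles of degree $0$.

Take $G'=G$. The trivial bundle occurs once, because $E$ is exceptional. At a torus-fixed point of $[P/H]$, every other $\tT$-equivariant line bundle of degree $0$ has non-zero weight. So the derived fiber of $G$ at such a point has only scalar invariant endomorphisms, and is one-dimensional. Hence $G$ is a shift of a line bundle. By \eqref{eq:koszul}, the objects of one group are then mutually orthogonal.

It follows that the radial object depends only on the label $\chi$. By symmetry under twists it equals $\iota_*(L_0\otimes\chi)$, for an equivariant line bundle $L_0$ on $P$ that does not depend on $\chi$. Symmetry under conjugation gives $L_0\cong L_0^{-1}$. But $\operatorname{Pic}^{\tT}(P)$ is the quotient of $\tM$ by a part of the basis $\tPhi_p$, so it is torsion-free. Hence $L_0$ is trivial.
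\end{proof}

\subsection{Crossing a special point}

We return to $X$. Let $v$ be a special point. Let $Y_+$ and $Y_-$ be the semistable loci just before and just after $v$ on its ray. A nearby ray passes from $Y_+$ to $Y_-$ on one of the two sides of $v$. On each side, Lemma \ref{lem:onewall} attaches \emph{standard radial objects} in $\Db_H(Y_+)$ to the circles of the edges crossed.

When points move in $\bC\setminus\{0\}$, their radial objects evolve by a simple rule: if two points exchange their arguments, the object of the inner one is mutated through that of the outer one.

\begin{lemma}\label{lem:vertex}
Let $b_p=v$. Transport the standard radial objects of $Z^p$ from one side of the line $\bR b_p$, along paths of parameters on which the values of $u$ are distinct and non-zero. The result depends only on the endpoint. On the other side of the line it consists of the standard radial objects.
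\end{lemma}

\begin{proof}
Let $\mathcal N\subset Y_v$ be the closed set of points whose $H$-orbit closure contains $p$. It contains the attracting and the repelling sets of all edges at $p$. So the standard objects and all their mutations are supported on $\mathcal N$.

There is a $\tT$-equivariant \'etale map from an invariant neighbourhood of $p$ to $T_p\tX$. It identifies $\mathcal N$ and its formal neighbourhood with those of the linear action. It therefore identifies the derived categories with support in $\mathcal N$, on all the semistable loci involved, and it respects the functors $\Psi$. The family $\tZ^p$ also depends only on the linear action. So it suffices to prove the lemma for the origin of the model and then restrict the equivariant structures from $T'$ to $T$.

The model has a global marking by Lemma \ref{lem:model}. It is standard on both sides by Lemma \ref{lem:rigid}. By (d) and Lemma \ref{lem:onewall} we can remove the circles of the edges met before $v$, and obtain a marking by $\Db_H(Y_+)$ over the strip. Any given path of parameters can be translated far out along a wide strip. There $Z^p$ is arbitrarily close to a part of $Z$. The radial objects of this part are orthogonal to those of the other edges and vertices at $v$. So they evolve by the rule above, and both claims follow.
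\end{proof}

\begin{proposition}\label{prop:strip}
The standard markings of two adjacent sectors extend to a common marking over the strip between them.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:onewall} we may discard the circles of the edges met before $v$ and work in $\Db_H(Y_+)$. The circles of the edges met after $v$ form an inner family. By (d) it has a standard marking by $\Db_H(Y_-)$ over the whole strip. After rescaling $u$, the inner family tends to $0$ as we go out along the strip.

Consider the limit family. It consists of the $Z^p$ with $b_p=v$, of the circles of the edges passing through $v$, and of the point $0$. To the point $0$ we attach the whole category $\Db_H(Y_-)$.

Transport the standard decomposition from one side. Radial objects of different vertices or edges have disjoint supports, so they do not interact. By Lemma \ref{lem:vertex} all radial objects are single-valued, and they are standard on the other side. The component of $0$ is their orthogonal, so it is single-valued too.

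The result is split. Indeed, Lemma \ref{lem:twist}(2) applies to $Z^p\cup\{0\}$, because $du=d\ttau_p(\tl)$ and we may put $\tl=0$ at the point $0$. By Lemmas \ref{lem:all} and \ref{lem:stable} we obtain a marking of the actual family over the strip. Here the inner family moves independently of every point that approaches it.

It remains to see that the inner objects are standard on the other side. We may assume $Y_-\ne\varnothing$. On each side the functors $\Psi$ compose to an embedding $\Db_H(Y_-)\to\Db_H(Y_+)$. Transport the first embedding by mutation functors. It then has the same image as the second, so the two differ by an autoequivalence $\Theta$ of $\Db_H(Y_-)$. We must show that $\Theta$ fixes all $\tT$-equivariant objects.

Since the limit family is split, $\Theta$ does not depend on the path of parameters. By Lemma \ref{lem:onewall} it does not depend on $\phi$. By symmetry, therefore,
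\[
\Theta(G\otimes L)\cong\Theta(G)\otimes L,\qquad\Theta(G^\vee)\cong\Theta(G)^\vee
\]
for all equivariant line bundles $L$ on $\tX$. Moreover, $\Theta$ is canonically the identity on the dense open set $Y^\circ$ of $v$-stable points.

Put $G=\Theta(\cO)$. Then $H^\bullet(G^\vee\otimes G\otimes L)\cong H^\bullet(L)$ on $[Y_-/H]$. Take for $L$ high powers of the GIT polarization, twisted by characters. We find that $G^\vee\otimes G$ is a sheaf, and that the injection $\cO\to G^\vee\otimes G$ is an isomorphism. So $G$ is a line bundle. It has the form $\cO(\Delta)$ for a divisor $\Delta$ disjoint from $Y^\circ$.

Since $G\cong G^\vee$, the divisor $2\Delta$ is the divisor of an $H$-invariant rational function. This function is regular away from finitely many points of $Y_v/\!/H$, which is a normal projective variety of dimension $n\ge2$. So it is constant, and $\Delta=0$.

Thus there are isomorphisms $\Theta(L)\cong L$ that extend the canonical ones on $Y^\circ$. They are natural in $L$ because $Y^\circ$ is dense. Every equivariant object has a resolution by sums of these line bundles. By the ample sequence argument of \cite[Proposition 2.16]{Or}, the isomorphisms extend to all objects.
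\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marking}]
By Proposition \ref{prop:strip} the standard markings glue to a marking over the set of $(\tau,s)$ with $s$ outside a closed bidisc. By the theorem of Hartogs and Lemma \ref{lem:hartogs} it extends to all $s\in\bC^2$. It is symmetric by uniqueness of continuation.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The decomposition at the origin}

Put $\tau=0$ and $s=0$. The points of $Z$ are the pairs $(\zeta,\eta)$ with $\zeta\in\QS_X$ and $e^\eta=S(\zeta)$, where $\eta$ is taken modulo $2\pi\ii M_0$. At such a point $u=\kappa(\zeta)$.

Choose a system of paths from the distinct values of $\kappa$. The marking of Theorem \ref{thm:marking} is split, so it gives a semiorthogonal decomposition of $\Db_\Gamma(X)$ in which the component of a value $c$ is a completely orthogonal sum
\[
\bigoplus_{\kappa(\zeta)=c}\ \bigoplus_\eta\ \cC_{\zeta,\eta}.
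\]
Each $\cC_{\zeta,\eta}$ is generated by an exceptional collection. By flatness, its length is the length of $\QS_X$ at $\zeta$.

Let $\chi\in M$. Moving $\tau$ from $0$ to $2\pi\ii\chi$ does not move $u$, and it subtracts $2\pi\ii\chi$ from $\eta$. By symmetry, $\cC_{\zeta,\eta}\otimes\chi=\cC_{\zeta,\eta+2\pi\ii\chi}$. We also have
\[
\Ext^\bullet_X(E,E')=\bigoplus_{\chi\in M/M_0}\Ext^\bullet_\Gamma(E,E'\otimes\chi).
\]
So forgetting the $\Gamma$-action embeds $\cC_{\zeta,\eta}$ fully faithfully into $\Db(X)$. The image $\cC_\zeta$ does not depend on $\eta$.

The categories $\cC_\zeta$ are semiorthogonal in the order of the paths, and completely orthogonal when the values $\kappa(\zeta)$ agree. They generate $\Db(X)$, because equivariant objects do.

\subsection{The Lefschetz structure}

Choose $\phi$ so that the rays from $0$ in the directions $\phi-2\pi j/m$ contain no non-zero value of $\kappa$. These rays cut the plane into $m$ wedges. Use the ray in the direction $\phi$ as the path from $0$. In the first wedge clockwise from it, choose disjoint paths that go to infinity inside the wedge. In the other wedges use their rotations.

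Put $\cR_\zeta=\cC_\zeta$ for $\zeta\in\QS_X^\circ$. Let $\cA$ be generated by the $\cC_\zeta$ of the first wedge. It has a full exceptional collection of length $k$.

Choose a linearization of $\cO_X(1)$ and move $\tau$ from $0$ to $2\pi\ii c_1^T(\cO_X(1))$. By homogeneity of the quantum product, this rotates the values of $\kappa$ through the angle $2\pi/m$, and acts on $\QS_X$ by a generator $g^{-1}$ of $\mu_m$. By symmetry it twists the marking by $\cO_X(1)$. Hence, if a path from $\zeta$ has component $\cC_\zeta$, then its rotation through $-2\pi/m$ starts at $g\zeta$ and has component $\cC_\zeta(1)$.

So the wedges contribute $\cA,\cA(1),\dots,\cA(m-1)$. This proves \eqref{eq:main} and (1). It also shows that $\cR_\zeta(1)$ is the component of $g\zeta$ for the ray in the direction $\phi-2\pi/m$. Pulling this ray back across the first wedge applies $\mathbf L_\cA$. This proves (2).

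\subsection{Automorphisms}

We first compare different choices of $\xi_1,\xi_2$. Over the axis $s_1=0$ the family $\tZ$ involves only $\xi_2$, and it is generically unramified.

For large $s_2$ the marking on this axis is standard, and the edges crossed are the half-lines with $\gamma_0=\beta_1$. The semistable loci met on the way are products of $\bC^*$ with the semistable loci of $X\times\bC$ for the action determined by $\xi_2$. Neither the labels nor the functors $\Psi$ involve $\xi_1$. So the $T$-equivariant objects of the marking over the whole axis depend only on $\xi_2$. In particular, so do the categories $\cC_\zeta$. Using the other axis, we see that they also depend only on $\xi_1$.

The identity component of $\Aut(X)$ fixes every exceptional object, by rigidity. Every other component contains an automorphism $f$ that normalizes $T$. These automorphisms act on $\mathfrak t$ through a finite group. So we may assume that all pairs $(f\xi_1,f'\xi_2)$ satisfy our conditions.

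The automorphism $f$ carries the decomposition constructed from $(\xi_1,\xi_2)$ to the one constructed from $(f\xi_1,f\xi_2)$. Both agree with the one constructed from $(\xi_1,f\xi_2)$. Hence $f$ takes $\cC_\zeta$ to $\cC_{f\zeta}$, which proves (3). The last assertion of Theorem \ref{thm:main} follows if $\Aut(X)$ is connected. It also follows if $\QS_X^\times$ is reduced, because then each $E_i$ generates some $\cC_\zeta$.

Finally, let $X=\mathrm G/\mathrm P$, where $\mathrm G$ is the identity component of $\Aut(X)$. The other components are represented by diagram automorphisms. We take for $\xi_2^0$ the sum of the positive coroots, which they fix. Then they preserve the marking over the axis $s_1=0$.

For each $\zeta$ choose $\eta$ so that $e^{\eta(\xi_2)}$ depends only on the orbit of $\zeta$ under diagram automorphisms. This is possible because its $N_2$-th power is the Seidel element of $\xi_2^0$, which is invariant. For small generic $s_2$, attach one path to each value of $u$. The objects of the points tending to the chosen $(\zeta,\eta)$ in the first wedge then form a collection $E_1,\dots,E_k$ that is permuted by $\Aut(X)$. This completes the proof of Theorem \ref{thm:main}. \qed

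\end{document}
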